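\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ul}[1]{{}^{*}\!{#1}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\scl}{sc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spf}{Spf}

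\title{The Tate--Voloch conjecture\\ over arbitrary fields of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the torsion points of a semi-abelian variety which lie outside a closed subvariety keep a positive distance from it, over every non-archimedean field of characteristic $0$ and residue characteristic $p$. The residue field and the value group are arbitrary. This settles the conjecture of Tate and Voloch in mixed characteristic. We deduce it from a description of the limit points of a subgroup of finite rank in the Berkovich space: each of them is Zariski dense in a translate of a semi-abelian subvariety.
\end{abstract}

\section{Introduction}
Let $C$ be a complete algebraically closed non-archimedean field of characteristic $0$, whose residue field $k$ has characteristic $p>0$. Let $A$ be a semi-abelian variety over $C$, and $X$ a closed subvariety of $A$. We embed $A$ into a projective space, choose homogeneous equations $f_1,\ldots,f_n$ of the closure of $X$, and put
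\[
 d(P,X)=\max_j\frac{\lvert f_j(P)\rvert}{\lVert P\rVert^{\deg f_j}}\qquad (P\in A(C)),
\]
where $\lVert P\rVert$ is the largest absolute value of a homogeneous coordinate. The subject of this article is the conjecture of Tate and Voloch \cite{TV}, which predicts that $d(P,X)$ has a positive lower bound on the torsion points $P\notin X$.

Tate and Voloch stated the conjecture for $C=\mathbb{C}_p$ and proved it for tori. Scanlon \cite{Sc1,Sc2} proved it when $A$ is defined over $\overline{\Q}_p$, and Corpet \cite{Cor} gave another proof when $X$ is also defined over $\overline{\Q}_p$. The survey \cite[\S 4]{Vol} restates the conjecture and points out that it should not be confined to this case. For related results, see \cite{Ser} on formal groups and \cite{dJLS} on prime-to-$p$ torsion over global function fields.

Let us indicate where the difficulty lies. If $A$ comes from a finite extension of $\Q_p$, a Galois group acts on the torsion points by isometries, and the proofs of Scanlon and Corpet rest on this action. In general no such action is available. If moreover $k$ is not algebraic over $\F_p$, then even the reduction of $A$ need not have a Frobenius endomorphism. Our main result needs neither.

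\begin{thm}[Theorem \ref{thm:TV}]\label{thm:TV-intro}
 There exist $c>0$ and finitely many subvarieties $Z_1,\ldots,Z_r$ of $X$, each a translate of a semi-abelian subvariety by a torsion point, such that every torsion point $P\in A(C)$ with $d(P,X)<c$ lies in some $Z_j$. In particular, a torsion point satisfies either $P\in X$ or $d(P,X)\ge c$.
\end{thm}

By extension of scalars, the last assertion holds over any non-archimedean field of mixed characteristic. The theorem also contains the Manin--Mumford conjecture, proved by Raynaud \cite{Ray} and Hindry \cite{Hin}, which we do not use. Our constant $c$ is not effective, and we do not treat fields of equal characteristic.

We obtain Theorem \ref{thm:TV-intro} from a statement on the Berkovich space $A^\an$. A subgroup $\Gamma$ of $A(C)$ has finite rank if $\dim_\Q\Gamma\otimes\Q<\infty$. The Zariski closure of $\xi\in A^\an$ means the closure of its image in the scheme $A$.

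\begin{thm}[Theorem \ref{thm:limit}]\label{thm:limit-intro}
 Let $\Gamma\subset A(C)$ be a subgroup of finite rank, and $\xi$ a point of the closure of $\Gamma$ in $A^\an$. Then the Zariski closure of $\xi$ is a translate of a semi-abelian subvariety by a point of $A(C)$.
\end{thm}

The proof goes as follows. The uniformization of $A$ involves a semi-abelian variety $G$ over $k$. Through tilting, $\Gamma$ is controlled by a finite-dimensional $\Q_p$-vector space $V$ of formal points of $G$ over a field of characteristic $p$. We write an element of an ultrapower of $V$ as a sum of terms whose valuations have different orders of magnitude. This shows that, up to a constant and a toric term, $\xi$ is the Teichm\"uller lift of a point of $G$ over an extension of $k$. We then show that the equations satisfied by such a lift are weighted homogeneous in logarithmic coordinates, and the Ax--Lindemann theorem finishes the proof.

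Both steps require a Frobenius. Although $G$ need not descend to a finite field $\F_q$, its formal group does up to isogeny. We choose the descent so that the coefficients of the isogeny lie in a regular extension of $\F_q$. Their distant Frobenius twists then behave like independent variables, uniformly for all the infinitely many coefficients. This is what allows an arbitrary residue field.

Several ingredients have precedents. Tilting was applied to questions of Tate--Voloch type by Xie \cite{Xie} and Qiu \cite{Qiu}, and our Teichm\"uller lifts come from the universal cover used in \cite{Qiu} (see also \cite{BG}, \cite[\S 3.1]{SW}). Sums of Frobenius twists appear in the work of Moosa and Scanlon \cite{MS}, and infinite powers of Frobenius in that of Hrushovski \cite{Hru}. Ultrapowers of perfectoid fields are studied in \cite{JK}. The use of a contracting automorphism to split an equation is related to Chai's rigidity theorem \cite{Cha}, and the appeal to the Ax--Lindemann theorem follows Pila and Zannier \cite{PZ}.

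The paper is organized as follows. In Section \ref{sec:formal}, we descend the formal group of $G$ to a finite field. In Section \ref{sec:cover}, we recall the uniformization of $A$ and define Teichm\"uller lifts. In Section \ref{sec:Teich}, we determine their Zariski closures. In Section \ref{sec:scales}, we study the ultrapower of $V$. In Section \ref{sec:limit}, we prove the two theorems.

\bigbreak
\noindent{\bfseries Notation}\quad
Let $\cO$ be the valuation ring of $C$ and $\m$ its maximal ideal. We normalize the valuation by $v(p)=1$ and put $\Lambda=v(C^\times)$, a divisible subgroup of $\R$. We write $\F$ for the algebraic closure of $\F_p$ in $k$.

Let $K$ be the tilt of $C$ (\cite[\S 3]{Sch}), with valuation ring $\cO_K$ and maximal ideal $\m_K$. It is a complete algebraically closed field of characteristic $p$ with value group $\Lambda$. The multiplicative map $K\to C$; $x\mapsto x^\sharp$ preserves $v$, and induces a ring isomorphism $\cO_K/\varpi^\flat\cong\cO/\varpi$ whenever $0<v(\varpi^\flat)=v(\varpi)\le 1$. We identify $k$ with a fixed maximal subfield of $\cO_K$, so that $\cO/p$ is a $k$-algebra. We also fix a homomorphism $\Lambda\to K^\times$; $a\mapsto t^a$ with $v(t^a)=a$.

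For a point $y$ of a formal group, $v(y)$ denotes the least valuation of its coordinates. We have $v(y\pm y')\ge\min\{v(y),v(y')\}$, and homomorphisms defined over $k$ do not decrease $v$. For a commutative group functor $G$, we put $\widetilde G=\varprojlim(G\xleftarrow{p}G\xleftarrow{p}\cdots)$.

\section{Preliminaries on formal groups}\label{sec:formal}
\subsection{Frobenius twists}
\begin{defn}
 A subfield $k_0$ of $k$ is \emph{admissible} with constant field $\F_q$ if it is the fixed field of an automorphism $\gamma$ of $k$ which restricts to $x\mapsto x^q$ on $\F$.
\end{defn}

Such a field is perfect and satisfies $k_0\cap\F=\F_q$. Hence it is linearly disjoint from $\F$ over $\F_q$.

\begin{lem}\label{lem:twist}
 \begin{enumerate}
  \item Every finitely generated subfield of $k$ lies in an admissible subfield.
  \item\label{item:generic} Let $k_0$ be admissible, and $\sum_jr_j\otimes x_j$ a non-zero element of $k_0\otimes_{\F_q}k$. Then $\sum_jr_j^{q^m}x_j\ne0$ for all but finitely many $m\in\Z$.
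 \end{enumerate}
\end{lem}

\begin{proof}
 Let $k_1$ be a finitely generated subfield, and put $\F_q=k_1\cap\F$. The field $k_1\F=k_1\otimes_{\F_q}\F$ has an automorphism which fixes $k_1$ and is $x\mapsto x^q$ on $\F$. It extends to $k$, which proves (i).

 For (ii), we may assume that the $x_j$ are non-zero and that the $r_j$ are linearly independent over $\F_q$, hence over $\F$. The field generated over $\F$ by all these elements has a real valuation $w$ with residue field $\F$; take a monomial valuation with rationally independent weights at a smooth point of a model. We extend $w$ to the perfect closure. Since the residue field is $\F$, the $\F$-span of the $r_j$ has a basis $(r'_l)$ with distinct values $w(r'_l)$. Writing $r_j=\sum_lc_{jl}r'_l$, we get
 \[
  \sum_jr_j^{q^m}x_j=\sum_l(r'_l)^{q^m}x_{l,m},\qquad x_{l,m}=\sum_jc_{jl}^{q^m}x_j .
 \]
 For each $m$ some $x_{l,m}$ is non-zero, and only finitely many elements of $k$ occur among the $x_{l,m}$. Two non-zero terms on the right can therefore have the same value only if $q^m(w(r'_l)-w(r'_{l'}))$ belongs to a fixed finite set for some $l\neq l'$. This happens for finitely many $m$.
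\end{proof}

\subsection{Descent to a finite field}
Let $G$ be a semi-abelian variety over $k$, and $\widehat G$ its formal group. We fix an admissible subfield $k_0$ over which $G$ is defined, and use coordinates on $\widehat G$ defined over $k_0$.

\begin{lem}\label{lem:descent}
 There exist a formal group $H$ of finite height over $\F_q$ and an isogeny $\varphi\colon H_k\to\widehat G$ given by power series with coefficients in $k_0$.
\end{lem}

\begin{proof}
 Let $D$ be the covariant Dieudonn\'e module of $\widehat G$ over $W(k)$, with operators $\mathsf{F}$ and $\mathsf{V}$. The automorphism $\gamma$ acts semilinearly on $D$ and commutes with them. Let $N_0$ be the $W(\F)[1/p]$-span of the $x\in D[1/p]$ satisfying $\mathsf{F}^ax=p^bx$ for some integers $a>0$ and $b$. By the Dieudonn\'e--Manin theorem (\cite[Chapter IV]{Dem}), we have $N_0\otimes_{W(\F)}W(k)=D[1/p]$.

 Thus $D_0=D\cap N_0$ is a $W(\F)$-lattice in $N_0$, stable under $\mathsf{F}$, $\mathsf{V}$ and $\gamma^{\pm1}$. By Lang's theorem, $D_0=D_0^\gamma\otimes_{W(\F_q)}W(\F)$. So $D_0^\gamma$ is the Dieudonn\'e module of a $p$-divisible group $H$ over $\F_q$. The inclusion $D_0^\gamma\otimes W(k)\to D$ defines an isogeny $H_k\to\widehat G$. In particular $H$ is connected. The isogeny commutes with $\gamma$, so its coefficients are fixed by $\gamma$.
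\end{proof}

We choose $n_0\ge0$ and an isogeny $\varphi'\colon\widehat G\to H_k$ with $\varphi\varphi'=p^{n_0}$ and $\varphi'\varphi=p^{n_0}$. Its coefficients also lie in $k_0$. Let $F\in\End(H)$ be the $q$-th power map on the coordinates. It is bijective on $H(\m_K)$, and $v(Fz)=qv(z)$.

\begin{lem}\label{lem:formal}
 \begin{enumerate}
  \item\label{item:iso} The map $\varphi\colon H(\m_K)\to\widehat G(\m_K)$ is an isomorphism of $\Q_p$-vector spaces. There is a constant $c_1$ with $v(z)\le v(\varphi(z))\le c_1v(z)$.
  \item\label{item:poly} The endomorphism $F$ is killed by a monic polynomial over $\Z_p$ whose roots are non-zero and have positive valuation.
  \item\label{item:lattice} Let $V$ be a finite-dimensional subspace of $H(\m_K)$. Then the sets $\{z\in V\mid v(z)\ge a\}$ for $a>0$ are $\Z_p$-lattices in $V$.
 \end{enumerate}
\end{lem}

\begin{proof}
 As $H$ is connected, we have $F^e=p\beta$ for some $e\ge1$ and $\beta\in\End(H)$. Hence $p$ has the inverse $\beta F^{-e}$ on $H(\m_K)$. Since $[p]$ factors through the $p$-th power Frobenius, we obtain
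 \begin{equation}\label{eq:p}
  p\,v(z)\le v(pz)\le q^ev(z).
 \end{equation}
 The same reasoning with the relative Frobenius shows that $p$ is bijective on $\widehat G(\m_K)$. Now (i) follows from the existence of $\varphi'$. For (ii), take the characteristic polynomial of $F$ acting on the finite free $\Z_p$-algebra $\End(H)$. The set in (iii) is a $\Z_p$-submodule. By \eqref{eq:p}, it spans $V$ and contains no line.
\end{proof}

Finally, we introduce the rings
\[
 \fB=W(k_0)\widehat\otimes_{W(\F_q)}\cO,\qquad \fB^\flat=k_0\widehat\otimes_{\F_q}\cO_K .
\]
An $\F_q$-basis of $k_0$ gives topological bases of them over $\cO$ and $\cO_K$. Consequently, a non-zero element of either ring is a scalar times an element with non-zero image in $k_0\otimes_{\F_q}k$. For $m\in\Z$, let
\[
 \psi_m\colon\fB\to\cO,\qquad\psi_m^\flat\colon\fB^\flat\to\cO_K
\]
be the continuous homomorphisms which are the identity on the second factor and are induced by $r\mapsto r^{q^{-m}}$ on $k_0$. Lemma \ref{lem:twist} \ref{item:generic} gives the following.

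\begin{cor}\label{cor:twist}
 If $b\in\fB$ (resp.\ $b\in\fB^\flat$) has non-zero image in $k_0\otimes_{\F_q}k$, then $\psi_m(b)$ (resp.\ $\psi^\flat_m(b)$) is a unit for all but finitely many $m$.
\end{cor}

\section{Uniformization and Teichm\"uller lifts}\label{sec:cover}
\subsection{Uniformization}
\begin{prop}\label{prop:unif}
 There exist an extension $\cE$ of an abelian scheme over $\cO$ by a split torus $T=\mathbb{G}_m^u$, with generic fiber $E$, and a surjective homomorphism $\rho\colon E^\an\to A^\an$ which is a local isomorphism and whose kernel is a finitely generated subgroup $M$ of $E(C)$.
\end{prop}

\begin{proof}
 For an abelian variety this is Raynaud's uniformization; see \cite[\S 8]{BL1} and \cite[\S 1]{BL2}. In general, $A$ is an extension of an abelian variety $A_0$ by a torus, classified by finitely many points of $A_0^\vee$. Let $E_0$ uniformize $A_0$, and let $B_0$ be its abelian quotient, which has good reduction. By the description of the Poincar\'e bundle in \cite[\S 6]{BL2}, the pull-back of this extension to $E_0^\an$ comes from $B_0$. Hence $A^\an\times_{A_0^\an}E_0^\an$ is the analytification of an extension $E$ of $B_0$ by a split torus. The points of $B_0^\vee(C)$ classifying $E$ extend over $\cO$, and so does $E$.
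\end{proof}

We identify $\Lie E$ with $\Lie A$ by $\rho$. The valuations of the coordinates on $T$ extend to a proper continuous map $\trop\colon E^\an\to\R^u$. On $E(C)$ it is a homomorphism onto $\Lambda^u$ with kernel $\cE(\cO)$, and it has the section $a\mapsto(t^a)^\sharp\in T(C)$.

From now on $G$ is the special fiber of $\cE$. The field $k$ is the inductive limit of the rings $\cO/\varpi$ for $\varpi\in\m$. Hence we can fix $\varpi$ with $0<v(\varpi)\le1$ and an isomorphism of group schemes
\[
 \cE\otimes\cO/\varpi\cong G\otimes_k\cO/\varpi
\]
which lifts the identity of $G$ and is the identity on $T$.

\subsection{Teichm\"uller lifts}
For a $\varpi$-adically complete $\cO$-algebra $S$, we put $\cE(S)=\varprojlim_n\cE(S/\varpi^n)$.

\begin{lem}\label{lem:lift}
 The reduction map $\widetilde\cE(S)\to\widetilde G(S/\varpi)$ is bijective.
\end{lem}

\begin{proof}
 By smoothness, $\cE(S/\varpi^{n+1})\to\cE(S/\varpi^n)$ is surjective, and its kernel is an $S/\varpi$-module. The kernel is thus killed by $p$, so the map becomes bijective in the limit along $p$.
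\end{proof}

For $y\in\widetilde G(S/\varpi)$, we write $y^\sharp\in\cE(S)$ for the $0$-th term of its lift. It is additive in $y$ and functorial in $S$. The same proof gives $\widetilde G(\cO_K)=\widetilde G(\cO/\varpi)$. By Lemma \ref{lem:formal} \ref{item:iso}, we thus have a homomorphism
\begin{equation}\label{eq:sharp}
 \widetilde G(k)\oplus\widehat G(\m_K)=\widetilde G(\cO_K)\xrightarrow{\ \sharp\ }\cE(\cO).
\end{equation}
It is surjective, because $\cE(\cO)$ is $p$-divisible, and its kernel is the Tate module $T_p\cE$. It is continuous on $\widehat G(\m_K)$. Indeed, if $v(p^{-n}y)\ge v(\varpi)$, then $y^\sharp\equiv0\pmod{\varpi^{n+1}}$.

\begin{lem}\label{lem:rank}
 Let $\Gamma'\subset E(C)$ be a subgroup of finite rank. There exists a finite-dimensional $\Q_p$-subspace $V$ of $\widehat G(\m_K)$ such that every element of $\Gamma'$ has the form
 \[
  (t^a)^\sharp+(c+y)^\sharp\qquad(a\in\Lambda^u,\ c\in\widetilde G(k),\ y\in V).
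 \]
\end{lem}

\begin{proof}
 By using the section of $\trop$, we may assume that $\Gamma'\subset\cE(\cO)$. The $\widehat G(\m_K)$-component $y$ of an element of $T_p\cE$ vanishes modulo $\varpi^\flat$. Hence the projection $T_p\cE\to\widehat G(\m_K)$ is continuous, and therefore $\Z_p$-linear. Choose finitely many elements which span $\Gamma'\otimes\Q$, and lift them along \eqref{eq:sharp}. Let $V$ be spanned by the $\widehat G(\m_K)$-components of these lifts and of a $\Z_p$-basis of $T_p\cE$. Every lift of an element of $\Gamma'$ has a non-zero integral multiple with component in $V$, which proves the lemma.
\end{proof}

For a perfect $k$-algebra $R$, we put $\cO_R=W(R)\widehat\otimes_{W(k)}\cO$. A homomorphism of $k$-algebras $R\to S/\varpi$ lifts uniquely to a homomorphism of $\cO$-algebras $\cO_R\to S$. As for $\fB$, a $k$-basis of $R$ gives a topological basis of $\cO_R$, so that
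\begin{equation}\label{eq:OR}
 \text{$\cO_R\setminus\{0\}$ consists of scalar multiples of elements with non-zero image in $R$.}
\end{equation}
In particular, for a perfect field $k'\supset k$, the ring $C_{k'}=\cO_{k'}[1/p]$ is a complete valued field with value group $\Lambda$. For $y\in\widetilde G(R)$, we call $y^\sharp\in\cE(\cO_R)$ the \emph{Teichm\"uller lift} of $y$.

\section{Zariski closures of Teichm\"uller lifts}\label{sec:Teich}
This section is devoted to the following proposition.

\begin{prop}\label{prop:Teich}
 Let $k'$ be an algebraically closed extension of $k$, and $y\in\widetilde G(k')$. Then the Zariski closure $Z\subset A$ of the point $\rho(y^\sharp)\in A(C_{k'})$ is a translate of a semi-abelian subvariety.
\end{prop}

\subsection{Specialization}
Write $y=(y_n)_{n\ge0}$. Let $Y\subset G$ be the closure of $y_0$ over $k$, and $d$ its dimension. Take a smooth closed point of $Y$, and let $R$ be the perfect closure of the henselization of its local ring. We embed $R$ into $k'$ compatibly with $y_0$. The isogeny $[p^n]$ is a purely inseparable isogeny followed by an \'etale one, and $R$ is perfect and strictly henselian. Hence $y\in\widetilde G(R)$.

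Subtracting from $y$ its specialization in $\widetilde G(k)$ only translates $Z$. So we may assume that this specialization is $0$. Then the chosen point of $Y$ is the origin. Local parameters $T_1,\ldots,T_d$ there give an embedding
\[
 R\subset\bigcup_nk[[T_1^{1/p^n},\ldots,T_d^{1/p^n}]].
\]
For $s\in\m_K^d$, evaluation at $s$ sends $y$ to a point $y(s)\in\widehat G(\m_K)$.

\begin{lem}\label{lem:identity}
 For every $N>0$, the variety $Z$ is the Zariski closure of the set of the points $\rho(y(s)^\sharp)$ with $v(s)\ge N$.
\end{lem}

\begin{proof}
 Let $\Spf\mathcal{A}$ be an affine open neighborhood of the origin in the formal completion of $\cE$. Since $R$ is local, $y^\sharp$ and all $y(s)^\sharp$ factor through it. On its generic fiber, the inverse image of a closed subvariety of $A$ is defined by elements of $\mathcal{A}$. Hence it suffices to show that, for $f\in\mathcal{A}$, we have $f(y^\sharp)=0$ in $\cO_{k'}$ if and only if $f(y(s)^\sharp)=0$ for all $s$ with $v(s)\ge N$.

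 Let $S$ be the $\varpi$-adic completion of $\bigcup_n\cO[[T_1^{1/p^n},\ldots,T_d^{1/p^n}]]$. By \eqref{eq:OR}, the maps $\cO_R\to\cO_{k'}$ and $\cO_R\to S$ are injective. Let $\sum_Ia_IT^I$ be the image of $f(y^\sharp)$ in $S$. By functoriality, we have $f(y(s)^\sharp)=\sum_Ia_I(s^I)^\sharp$. This proves the ``only if'' part.

 Suppose that the series is non-zero. Modulo any power of $\varpi$, its exponents have bounded denominators. Therefore, on $\R_{>0}^d$, the function $\min_I(v(a_I)+\langle I,r\rangle)$ of $r$ is locally the minimum of finitely many distinct affine functions. We can thus find $r\in\Lambda^d$, with all coordinates at least $N$, for which the minimum is attained only once. For $s=t^r$ we get $f(y(s)^\sharp)\ne0$.
\end{proof}

\subsection{Homogeneity of the equations}
We apply Section \ref{sec:formal} with an admissible field $k_0$ over which $G$, $Y$ and the parameters $T_j$ are defined. Then
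\[
 z(s)=\varphi'(y(s))\in H(\m_K)
\]
is given by power series in $s$ with coefficients in $k_0$ and without constant terms.

The map $\ell\colon H(\m_K)\to\Lie A$; $z\mapsto\log(\varphi(z)^\sharp)$ is additive and continuous, hence $\Q_p$-linear. Let $h$ be the degree of the polynomial in Lemma \ref{lem:formal} \ref{item:poly}. We put $L=(\Lie A)^h$ and
\[
 \Phi(z)=\bigl(\ell(z),\ell(Fz),\ldots,\ell(F^{h-1}z)\bigr)\in L.
\]
Then $\Phi(Fz)=\Theta\Phi(z)$, where the automorphism $\Theta$ of $L$ is given by the companion matrix of that polynomial. Let $\pr\colon L\to\Lie A$ be $p^{-n_0}$ times the first projection. If $v(s)$ is large enough, we have
\begin{equation}\label{eq:exp}
 \rho(y(s)^\sharp)=\exp\bigl(\pr\Phi(z(s))\bigr).
\end{equation}

Decompose $L=\bigoplus_{\mu>0}L_\mu$ according to the valuations $\mu\in\Q$ of the eigenvalues of $\Theta$. We give weight $\mu$ to the linear coordinates on $L_\mu$. A power series on $L$ is then a sum $f=\sum_\nu f_\nu$ of weighted homogeneous polynomials, and the weights $\nu$ run through a discrete subset of $\Q_{\ge0}$.

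If $\mu e\in\Z$ with $e\geq 1$, the automorphism $p^{-\mu e}\Theta^e$ of $L_\mu$ comes from a matrix over $\Q_p$ whose eigenvalues are units. It therefore lies in a compact group. Hence there are integers $m_i\to\infty$ such that $\mu m_i\in\Z$ and
\begin{equation}\label{eq:recur}
 p^{-\mu m_i}\Theta^{m_i}\vert_{L_\mu}\longrightarrow\mathrm{id}\qquad\text{for every $\mu$ which occurs.}
\end{equation}

\begin{lem}\label{lem:homog}
 Let $f$ be a power series on $L$ converging near $0$. Assume that $f(\Phi(z(s)))=0$ whenever $v(s)$ is large enough. Then $f_\nu(\Phi(z(s)))=0$ for all $\nu$ and all $s\in\m_K^d$.
\end{lem}

\begin{proof}
 Fix $s$, and write $z(s)=\sum_Ic_Is^I$ with $c_I\in k_0^{\dim H}$. We consider the point $\mathbf{z}=\sum_Ic_I\otimes s^I$ of $H$ over $\fB^\flat$. Its coordinates are topologically nilpotent, and
 \[
  \psi_m^\flat(\mathbf{z})=F^{-m}z(s^{q^m}).
 \]
 We regard $\fB^\flat$ as a $k$-algebra through $\cO_K$, so that $\psi_m^\flat$ commutes with $\varphi$. As $\fB^\flat$ is perfect, the operator $\beta F^{-e}$ in the proof of Lemma \ref{lem:formal} provides compatible $p$-power roots of $\mathbf{z}$. Moreover $\fB^\flat/\varpi^\flat=\fB/\varpi$. Thus the formula defining $\Phi$ makes sense for $\mathbf{z}$, and gives $\mathbf{u}\in L\otimes_C\fB[1/p]$. By functoriality, we have
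 \[
  \Theta^m\psi_m(\mathbf{u})=\Phi(z(s^{q^m})).
 \]
 Hence $f(\Theta^m\psi_m(\mathbf{u}))=0$ for all large $m$.

 We prove by induction on $\nu$ that $f_\nu(\Theta^j\mathbf{u})=0$ for every $j\ge0$. Assume this for all smaller weights, and let $\nu^+$ be the weight following $\nu$. The vectors $\psi_m(\mathbf{u})$ are bounded, and $\Theta^m$ has norm $O(\lvert p\rvert^{\mu m})$ on $L_\mu$. So the terms of weight greater than $\nu$ contribute $O(\lvert p\rvert^{\nu^+m})$ to $f(\Theta^m\psi_m(\mathbf{u}))$. The terms of smaller weight vanish by the induction hypothesis, since $\psi_m$ is a homomorphism of $C$-algebras after inverting $p$. Therefore
 \[
  \psi_m\bigl(f_\nu(\Theta^m\mathbf{u})\bigr)=O(\lvert p\rvert^{\nu^+m}).
 \]
 Take $m=m_i+j$ and divide by $p^{\nu m_i}$. By \eqref{eq:recur}, the elements $p^{-\nu m_i}f_\nu(\Theta^{m_i+j}\mathbf{u})$ converge to $b=f_\nu(\Theta^j\mathbf{u})$ in $\fB[1/p]$. As each $\psi_m$ has norm at most $1$, we get $\psi_{m_i+j}(b)\to0$. Corollary \ref{cor:twist} now forces $b=0$.

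 The lemma follows by applying $\psi_0$ to $f_\nu(\mathbf{u})=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Teich}}
We use the Ax--Lindemann theorem in the following form (\cite{Ax}; see also \cite[Theorem 3.8]{Kir}).

\begin{thm}\label{thm:Ax}
 Let $A$ be a complex semi-abelian variety, and $W$ an irreducible algebraic variety with a morphism $\alpha\colon W\to\Lie A$. Then the Zariski closure of $\exp(\alpha(W))$ is a translate of a semi-abelian subvariety.
\end{thm}

It has the following consequence over $C$. Suppose that $w\in W(C)$ satisfies $\alpha(w)=0$, and that $\exp\circ\,\alpha$ maps the formal completion of $W$ at $w$ into a closed subvariety $Z$. Then $Z$ contains a semi-abelian subvariety whose Lie algebra contains $\alpha(W)$. Indeed, the data descend to a countable algebraically closed field, which we embed into $\mathbb{C}$. There the formal inclusion gives $\exp(\alpha(W))\subset Z$ by analytic continuation.

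\begin{proof}[Proof of Proposition \ref{prop:Teich}]
 Consider the convergent power series $f=g\circ\exp\circ\pr$ on $L$, where $g$ runs through the ideal of $Z$ in the local ring of $A$ at the origin. By Lemma \ref{lem:identity} and \eqref{eq:exp}, they satisfy the assumption of Lemma \ref{lem:homog}. Let $W\subset L$ be the common zero locus of all their homogeneous components $f_\nu$. Then $\Phi(z(s))\in W$ for every $s$.

 The set $W$ is stable under an action of $\mathbb{G}_m$ with positive weights. Hence each irreducible component $W_j$ of $W$ contains $0$. By construction, $\exp\circ\pr$ maps the formal completion of $W_j$ at $0$ into $Z$. Thus $Z$ contains a semi-abelian subvariety $A_j$ with $\pr(W_j)\subset\Lie A_j$.

 By \eqref{eq:exp}, we have $\rho(y(s)^\sharp)\in\bigcup_jA_j$ when $v(s)$ is large. Lemma \ref{lem:identity} then gives $Z=\bigcup_jA_j$. As $Z$ is irreducible, it is one of the $A_j$.
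\end{proof}

\section{Separation of scales}\label{sec:scales}
\subsection{Notation for ultrapowers}
We fix a non-principal ultrafilter on a countable set, and denote ultrapowers by $\ul K$, $\ul k$, $\ul\Z$ and so on. The field $\ul K$ is algebraically closed. It has a valuation $v$ with value group $\ul\Lambda\subset\ul\R$, and the subfield $\ul k$ maps isomorphically onto its residue field. An element of $\ul\R$ is \emph{finite} if its absolute value is less than some integer, and \emph{infinitesimal} if it is less than every positive real number.

Two positive elements of $\ul\R$ have the same \emph{scale} if their ratio and its inverse are finite. The scales form a totally ordered set, and $\mathbf{1}$ denotes the scale of $1$. For a formal point $y\ne0$ over $\ul K$, we write $\scl(y)$ for the scale of $v(y)$. We regard $\scl(0)$ as larger than every scale.

Each scale $\sigma$ contains $p^m$ for some $m\in\ul\Z$, which is unique modulo $\Z$. We put
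\[
 \Lambda_\sigma=p^m\Lambda\subset\ul\Lambda,\qquad K^\sigma=\{x^{p^m}\mid x\in K\}\subset\ul K .
\]
They do not depend on the choice of $m$. The positive elements of $\Lambda_\sigma$ have scale $\sigma$, so the sum of the $\Q$-vector spaces $\Lambda_\sigma$ is direct. For a set $I$ of scales, we put $\Lambda_I=\bigoplus_{\sigma\in I}\Lambda_\sigma$. Let $\Omega_I$ be the compositum of $\ul k$ and the fields $K^\sigma$ for $\sigma\in I$.

\begin{lem}\label{lem:indep}
 Let $N$ and $N'$ be subfields of $\ul K$ with $v(N^\times)\cap v(N'^\times)=0$. Assume that they contain a common subfield $\kappa\subset\ul k$ which maps onto the residue field of $N$. Then they are linearly disjoint over $\kappa$, and the value group of $NN'$ is $v(N^\times)+v(N'^\times)$.
\end{lem}

\begin{proof}
 Two elements of $N$ with the same value are proportional over $\kappa$ modulo elements of larger value. Hence a finite-dimensional $\kappa$-subspace of $N$ has a basis $(x_j)$ with distinct values. In a sum $\sum_jx_jx'_j$ with $x'_j\in N'$, the non-zero terms have distinct values. So the sum has the value of one of its terms.
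\end{proof}

\subsection{Leading terms}
In this subsection and the next, $G$ is an arbitrary semi-abelian variety over $k$, and we use the notation of Section \ref{sec:formal} for it. For $x\in G(\ul K)$ and a field $N$ with $\ul k\subset N\subset\ul K$, we write $N(x)$ for the field of definition of $x$ over $N$.

Let $V$ be a finite-dimensional $\Q_p$-subspace of $\widehat G(\m_K)$. By Lemma \ref{lem:formal} \ref{item:poly}, we can enlarge $V$ so that $\varphi^{-1}(V)$ is stable under $F$, and hence under $F^{-1}$. We assume this.

\begin{lem}\label{lem:leading}
 Let $y\in\ul V$ and $\sigma=\scl(y)$.
 \begin{enumerate}
  \item If $\sigma\ge\mathbf{1}$, there exists $g\in V$ with $\scl(y-g)>\mathbf{1}$.
  \item If $\sigma<\mathbf{1}$, there exists $y_1\in\ul V$ such that $\scl(y-y_1)>\sigma$ and the field $\Omega_{\{\sigma\}}(y_1)$ has value group $\Lambda_\sigma$.
 \end{enumerate}
 Moreover, $\Omega_{\{\sigma\}}$ has value group $\Lambda_\sigma$ for every scale $\sigma$.
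\end{lem}

\begin{proof}
 The last assertion is Lemma \ref{lem:indep} for $N=K^\sigma$ and $N'=\ul k$. Put $z=\varphi^{-1}(y)$, which has the same scale as $y$ by Lemma \ref{lem:formal} \ref{item:iso}. In case (i), $z$ lies in the ultrapower of one of the lattices in Lemma \ref{lem:formal} \ref{item:lattice}. The lattice is compact, and the image under $\varphi$ of the limit of $z$ has the required property.

 We prove (ii). Choose $m=(m_i)\in\ul\Z$ with $1\le v(F^{-m}z)<q$. Then $m$ is infinite, and $q^m$ has scale $\sigma$. As in (i), there exists $g\in\varphi^{-1}(V)$ with $\scl(F^{-m}z-g)>\mathbf{1}$. We put $y_1=\varphi(F^mg)$, so that $\scl(y-y_1)>\sigma$.

 Consider the ring homomorphism
 \[
  j\colon\fB^\flat\to\ul\cO_K;\qquad b\mapsto\bigl(\psi^\flat_{m_i}(b)^{q^{m_i}}\bigr)_i .
 \]
 It sends $r\otimes x$ to $rx^{q^m}$. Write a non-zero $b$ as $(1\otimes x)b_1$, where $b_1$ has non-zero image in $k_0\otimes_{\F_q}k$. Since $m$ is infinite, Corollary \ref{cor:twist} shows that $j(b_1)$ is a unit. Hence $v(j(b))=q^mv(x)$. It follows that the fraction field $N$ of $j(\fB^\flat)$ has value group $\Lambda_\sigma$, and that its subfield $k_0\cdot k^{q^m}\subset\ul k$ maps onto its residue field. By Lemma \ref{lem:indep}, the field $\ul k\cdot N$ also has value group $\Lambda_\sigma$.

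 This field contains $K^\sigma$. It also contains the coordinates of $y_1$. Indeed, a function on $G$ which is defined over $k_0$ and regular at the origin pulls back under $\varphi$ to a power series $\sum_Ic_Iz^I$ over $k_0$. Its value at $y_1$ is $j(\sum_Ic_I\otimes g^I)$. This proves (ii).
\end{proof}

\subsection{Removal of the finite scale}
The next proposition is the key step. It says that, up to a constant point and an infinitely small error, an element of $\ul V$ generates a field whose values are all infinitesimal. The set $I$ will take care of the toric part of the uniformization.

\begin{prop}\label{prop:key}
 Let $V$ be a finite-dimensional $\Q_p$-subspace of $\widehat G(\m_K)$, and $y\in\ul V$. Let $\sigma<\mathbf{1}$ be a scale with $\sigma\le\scl(y)$, and $I$ a finite subset of the interval $[\sigma,\mathbf{1})$. Then there exist $g\in\widehat G(\m_K)$ and $y'\in\widehat G(\ul\m_K)$ such that
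 \begin{enumerate}
  \item $\scl(y-g-y')>\mathbf{1}$, and
  \item the value group of $\Omega_I(y')$ is contained in $\Lambda_{[\sigma,\mathbf{1})}$.
 \end{enumerate}
\end{prop}

\begin{proof}
 We argue by induction on $\dim G$, and enlarge $V$ as above. Note that (i) implies $\scl(y')\ge\sigma$.

 We apply Lemma \ref{lem:leading} (ii) to $y$, then to $y-y_1$, and so on, as long as the remainder has scale less than $\mathbf{1}$. This gives non-zero points $y_1,y_2,\ldots\in\ul V$ and scales $\sigma\le\sigma_1<\sigma_2<\cdots<\mathbf{1}$ such that
 \[
  \scl(y-y_1-\cdots-y_{i-1})=\sigma_i
 \]
 and $\Omega_{\{\sigma_i\}}(y_i)$ has value group $\Lambda_{\sigma_i}$.

 Suppose first that the process stops after $n\ge 0$ steps, as it does when $G=0$. We put $y'=y_1+\cdots+y_n$, and apply Lemma \ref{lem:leading} (i) to $y-y'$ to get $g$. Then (i) holds, and (ii) follows from Lemma \ref{lem:indep}.

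 Suppose next that the process does not stop. Let $W_i\subset G_{\ul k}$ be the Zariski closure of $y_i$ over $\ul k$. It is irreducible and of positive dimension. It contains the origin, to which $y_i$ reduces. The connected algebraic subgroups generated by $\bigcup_{j\ge i}W_j$ decrease with $i$, and so they are equal to a fixed subgroup $B\ne0$ for large $i$. This $B$ is defined over $k$, since it is the closure of its torsion points of order prime to $p$.

 Choose $i_0$ so large that $B$ is generated by $\bigcup_{j\ge i_0}W_j$ and that $I=I^-\sqcup I^+$, where the elements of $I^-$ are less than $\sigma_{i_0}$ and those of $I^+$ are greater than every $\sigma_i$. The closures of $W_{i_0}+\cdots+W_n$ increase with $n$ and eventually stabilize. The limit is stable under translation by $W_j$ for all large $j$, hence under $B$. It is therefore equal to $B$. Fix $n$ such that $W_{i_0}+\cdots+W_n$ is dense in $B$, and put
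 \[
  b=y_{i_0}+\cdots+y_n,\qquad r=y-(y_1+\cdots+y_n).
 \]
 By Lemma \ref{lem:indep}, the fields $\ul k(y_i)$ are linearly disjoint over $\ul k$. Hence $b$ is a generic point of $B$ over $\ul k$, and the value group of $\ul k(b)$ lies in $\Lambda_{[\sigma_{i_0},\sigma_n]}$. We have $\scl(r)=\sigma_{n+1}$.

 Let $\pi\colon G\to\overline G=G/B$ be the projection. We apply the induction hypothesis to $\pi(r)\in\ul{\pi(V)}$, with the scale $\sigma_{n+1}$ and the set $I^+$. Let $\overline g$ and $\overline r$ be the resulting points, so that $\scl(\pi(r)-\overline g-\overline r)>\mathbf{1}$.

 Choose a smooth subvariety of $G$ through the origin which is \'etale over $\overline G$ there. By Hensel's lemma, it provides a section $\iota$ of $\pi$ on formal points. This section preserves $v$, and $\iota(x)$ is algebraic over $\ul k(x)$. We put
 \[
  g=\iota(\overline g),\qquad r'=\iota(\overline r),\qquad
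  w=\iota\bigl(\pi(r)-\overline g-\overline r\bigr),\qquad r_B=r-g-r'-w.
 \]
 Then $\scl(w)>\mathbf{1}$, and $r_B$ is a formal point of $B$ with $\scl(r_B)\ge\sigma_{n+1}$. Define
 \[
  y'=(y_1+\cdots+y_{i_0-1})+(b+r_B)+r'.
 \]
 We have $y-g-y'=w$, which gives (i).

 It remains to check (ii). The field $\Omega_I(y')$ lies in the compositum of
 \[
  N_1=\Omega_{I^-}(y_1,\ldots,y_{i_0-1}),\qquad N_2=\ul k(b+r_B),\qquad N_3=\Omega_{I^+}(r').
 \]
 The value group of $N_1$ lies in $\Lambda_{[\sigma,\sigma_{i_0})}$ by Lemma \ref{lem:indep}. That of $N_3$ lies in $\Lambda_{[\sigma_{n+1},\mathbf{1})}$, because $N_3$ is algebraic over $\Omega_{I^+}(\overline r)$.

 For $N_2$, let $f\ne0$ be an element of the local ring of $B_{\ul k}$ at the origin. As $b$ is generic, $f(b)\ne0$, and $v(f(b))$ is zero or of scale at most $\sigma_n$. On the other hand, $v(f(b+r_B)-f(b))\ge v(r_B)$, which has larger scale. Hence $v(f(b+r_B))=v(f(b))$. So $N_2$ has the same value group as $\ul k(b)$, and this lies in $\Lambda_{[\sigma_{i_0},\sigma_n]}$.

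 The three intervals are disjoint. Two applications of Lemma \ref{lem:indep} now give (ii).
\end{proof}

\begin{cor}\label{cor:key}
 Let $y\in\ul V$, and let $\varepsilon_1,\ldots,\varepsilon_u\in\ul\Lambda$ be infinitesimal. Then there exist $g\in\widehat G(\m_K)$, $y'\in\widehat G(\ul\m_K)$ and a field $N$ with $\ul k\subset N\subset\ul K$ such that
 \begin{enumerate}
  \item $\scl(y-g-y')>\mathbf{1}$,
  \item $y'\in G(N)$ and $t^{\varepsilon_1},\ldots,t^{\varepsilon_u}\in N$, and
  \item every element of $v(N^\times)$ is infinitesimal.
 \end{enumerate}
\end{cor}

\begin{proof}
 Let $\Delta$ be the sum of the $\Lambda_\sigma$ for $\sigma<\mathbf{1}$. It is a subspace of the $\Q$-vector space of infinitesimal elements of $\ul\Lambda$. We can therefore find infinitesimal elements $\eta_1,\ldots,\eta_l$, linearly independent modulo $\Delta$, and a finite set $I$ of scales less than $\mathbf{1}$, such that every $\varepsilon_j$ lies in $\Lambda_I+\sum_i\Z\eta_i$.

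 Apply Proposition \ref{prop:key} with this $I$ and a sufficiently small $\sigma$, and put $N=\Omega_I(y')(t^{\eta_1},\ldots,t^{\eta_l})$. Since $t^\delta\in\Omega_I$ for $\delta\in\Lambda_I$, we have (ii). Distinct monomials in the $t^{\eta_i}$ have distinct values modulo $\Delta$. Hence $v(N^\times)\subset\Delta+\sum_i\Z\eta_i$, which gives (iii).
\end{proof}

\section{Limit points and torsion points}\label{sec:limit}
\subsection{Limit points of subgroups of finite rank}
We return to the notation of Section \ref{sec:cover}.

\begin{thm}\label{thm:limit}
 Let $\Gamma\subset A(C)$ be a subgroup of finite rank, and $\xi$ a point of its closure in $A^\an$. Then the Zariski closure of $\xi$ is a translate of a semi-abelian subvariety by a point of $A(C)$.
\end{thm}

Before the proof, we pass from ultrapowers to fields with real valuations. The elements of $\ul C$ whose valuation is bounded below by an integer form a valuation ring. Let $\mathbf{C}$ be its residue field. The standard part of $v$ induces a real valuation on $\mathbf{C}$, for which $\mathbf{C}$ is complete by countable saturation. We write $\mathbf{O}$ for its valuation ring. In the same way we obtain $\mathbf{K}$ and $\mathbf{O}_K$ from $\ul K$. These two fields are algebraically closed.

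The ring $\mathbf{O}/\varpi$ is the localization of $\ul\cO/\varpi$ at the elements of infinitesimal valuation, and similarly for $\mathbf{O}_K/\varpi^\flat$. Therefore the isomorphism $\cO/\varpi\cong\cO_K/\varpi^\flat$ induces
\begin{equation}\label{eq:ultratilt}
 \mathbf{O}/\varpi\cong\mathbf{O}_K/\varpi^\flat .
\end{equation}
A family of points of $E(C)$ on which $\trop$ is bounded defines a point of $E(\mathbf{C})$, which we call its limit. Taking limits is additive.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
 The group $\Gamma'=\rho^{-1}(\Gamma)$ has finite rank and is countable. As $\rho$ is a surjective local isomorphism, $\xi$ lifts to a point $\xi'$ of the closure of $\Gamma'$. We may assume that $\xi'\notin\Gamma'$. Then there is a non-principal ultrafilter on $\Gamma'$ converging to $\xi'$, and we use it to form all ultrapowers. The limit $e\in E(\mathbf{C})$ of the tautological family $(e_i)$ lies over $\xi'$. So we have to determine the Zariski closure $Z$ of $\rho(e)$.

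 By Lemma \ref{lem:rank}, we can write
 \[
  e_i=(t^{a_i})^\sharp+(c_i+y_i)^\sharp\qquad(a_i\in\Lambda^u,\ c_i\in\widetilde G(k),\ y_i\in V).
 \]
 The $a_i$ converge to $\overline a=\trop(\xi')$ along the ultrafilter. Since $\R/\Lambda$ is torsion-free, we can choose the coordinates on $T$ so that the first $u_1$ coordinates of $\overline a$ are linearly independent over $\Q$ modulo $\Lambda$, and the others lie in $\Lambda$. Let $T_1=\mathbb{G}_m^{u_1}$ be the corresponding factor of $T$. We write
 \[
  a_i=a'_i+a''+\varepsilon_i,
 \]
 where $a'_i$ consists of the first $u_1$ coordinates of $a_i$, and $a''$ of the remaining coordinates of $\overline a$. Then $\varepsilon=(\varepsilon_i)$ is infinitesimal.

 We apply Corollary \ref{cor:key} to $y=(y_i)$ and the coordinates of $\varepsilon$, and get $g$, $y'$ and $N$. We have $e=e_0+e_1+e_2$, where
 \[
  e_0=(t^{a''})^\sharp+g^\sharp,\qquad e_1=\lim\,(t^{a'_i})^\sharp,\qquad
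  e_2=\lim\,\bigl((t^{\varepsilon_i})^\sharp+(c_i+y_i-g)^\sharp\bigr).
 \]
 Here $e_0\in E(C)$, $e_1\in T_1(\mathbf{C})$ and $e_2\in\cE(\mathbf{O})$.

 We claim that $e_2$ is a Teichm\"uller lift. The coordinates of $t^{\varepsilon/p^n}$ become units in $\mathbf{O}_K$. So the system $(t^{\varepsilon/p^n})_n$ and the family $(c_i+y_i-g)_i$ define elements of $\widetilde G(\mathbf{O}_K)$. Let $\mathbf{y}=(\mathbf{y}_n)_n$ be their sum. The corresponding sum in $\widetilde\cE(\mathbf{O})$ has $0$-th term $e_2$, and it agrees with $\mathbf{y}$ modulo $\varpi$ under \eqref{eq:ultratilt}. Hence $e_2=\mathbf{y}^\sharp$ by Lemma \ref{lem:lift}.

 By Corollary \ref{cor:key} (iii), $N$ embeds into $\mathbf{O}_K$ as a trivially valued subfield. By (i), the point $y-g-y'$ vanishes in $G(\mathbf{O}_K)$. Together with (ii) and the inclusion $\ul k\subset N$, this shows that $\mathbf{y}_0\in G(N)$. The algebraic closure $k'$ of $N$ in $\mathbf{K}$ is again trivially valued. As $[p^n]$ is finite, we have $\mathbf{y}\in\widetilde G(k')$. The map $k'\to\mathbf{O}_K/\varpi^\flat=\mathbf{O}/\varpi$ lifts to $\cO_{k'}\to\mathbf{O}$, which is isometric by \eqref{eq:OR}. Under the resulting embedding $C_{k'}\subset\mathbf{C}$, the point $e_2$ is the Teichm\"uller lift of $\mathbf{y}$. This proves the claim.

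 By Proposition \ref{prop:Teich}, the Zariski closure $Z_2$ of $\rho(e_0+e_2)$ is a translate of a semi-abelian subvariety. Let $A_1$ be the Zariski closure of the divisible group $\rho(T_1(C))$, which is a semi-abelian subvariety. Since $\rho$ maps $T_1^\an$ into $A_1^\an$, we have $Z\subset Z_2+A_1$.

 For the reverse inclusion, consider the points $x$ of the analytic torus $T_1^\an$ over $C_{k'}$ such that $\rho(e_0+e_2+x)\in Z$. They form a closed analytic subset, which is cut out by everywhere convergent Laurent series over $C_{k'}$. These series vanish at $e_1$. However, the valuations of the coordinates of $e_1$ are linearly independent modulo $v(C_{k'}^\times)=\Lambda$. So the non-zero terms of such a series have distinct valuations at $e_1$, and the series must be zero. Thus $\rho(e_0+e_2)\in Z-\rho(x)$ for every $x\in T_1(C)$. We conclude that $Z=Z_2+A_1$.
\end{proof}

\subsection{Distance from torsion points}
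The formula defining $d(\,\cdot\,,X)$ extends to a continuous function on $A^\an$, whose zero set is $X^\an$. We use only this property, so the choices made in the definition are immaterial.

\begin{thm}\label{thm:TV}
 Let $X$ be a closed subvariety of $A$. There exist $c>0$ and finitely many translates $Z_1,\ldots,Z_r\subset X$ of semi-abelian subvarieties by torsion points, such that every torsion point $P$ with $d(P,X)<c$ lies in $Z_1\cup\cdots\cup Z_r$.
\end{thm}

\begin{proof}
 Let $\mathcal{T}$ be the closure of the torsion subgroup in $A^\an$. A torsion point lifts to a point of $E(C)$ with a non-zero multiple in $M$. After changing the lift by an element of $M$, we may assume that its image under $\trop$ lies in a fixed bounded set. As $\trop$ is proper, $\mathcal{T}$ is compact.

 Let $\xi\in\mathcal{T}\cap X^\an$. By Theorem \ref{thm:limit}, its Zariski closure $Z_\xi\subset X$ has the form $x+A'$, where $x\in A(C)$ and $A'$ is a semi-abelian subvariety. The projection $\pi\colon A\to A/A'$ sends $\xi$ to the $C$-point $\pi(x)$. The logarithm is injective on a small open subgroup of $(A/A')^\an$, so this subgroup is torsion-free. Hence $\pi(x)$ has an open neighborhood which contains no torsion point other than possibly $\pi(x)$. Its inverse image $U_\xi$ is an open neighborhood of $\xi$ all of whose torsion points lie in $Z_\xi$. There is at least one such point, because $\xi\in\mathcal{T}$. So $Z_\xi$ is a translate of $A'$ by a torsion point.

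 Finitely many of the sets $U_\xi$ cover $\mathcal{T}\cap X^\an$. Their complement in $\mathcal{T}$ is compact and does not meet $X^\an$. Therefore $d(\,\cdot\,,X)$ has a positive lower bound $c$ on it. This completes the proof.
\end{proof}

For a general subgroup of finite rank no such lower bound holds, since the subgroup can accumulate at points of $X(C)$. Theorem \ref{thm:limit} shows that, in the following situation, nothing else happens.

\begin{cor}
 Assume that $A$ is an abelian variety, and that $X$ contains no translate of a non-zero abelian subvariety. Let $\Gamma\subset A(C)$ be a subgroup of finite rank. Then every sequence $(P_n)$ in $\Gamma$ with $d(P_n,X)\to0$ has a subsequence converging to a point of $X(C)$.
\end{cor}

\begin{proof}
 The sequence has a cluster point in the compact space $A^\an$, and this point lies in $X^\an$. By Theorem \ref{thm:limit} and the assumption on $X$, it is a $C$-point. Such a point has a countable basis of neighborhoods.
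\end{proof}

\end{document}
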